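# Positive Lyapunov Exponent in Anharmonic Chains with Additive Noise, Uniformly in the Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a chain of anharmonic oscillators with weak friction and additive white noise has a positive Lyapunov exponent, for a range of frictions that does not shrink as the chain grows. For the $\phi^4$ chain this holds at every temperature and every coupling strength. For a general polynomial potential it holds whenever the specific heat differs from that of a harmonic chain. The main step shows that a small exponent would force the response functions of the infinite Hamiltonian chain to be bounded and to have a mean value. An identity for the Lagrangian rules this out.

## 1 Introduction

Positive Lyapunov exponents are easy to observe and hard to prove. Noise makes the problem more accessible, and one mechanism is now well understood for a single oscillator. If the frequency depends on the amplitude, random kicks are converted into phase differences, which may grow exponentially. This is called shear-induced chaos [15]. Chemnitz and Engel [9] established it for the Hopf normal form with additive noise, and Baxendale [1] extended their result. It is asked in [9] whether the phenomenon can be proved for a broad class of oscillators.

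We study this question for a macroscopic system. Let $V$ be a polynomial of degree $2m\ge4$ with positive leading coefficient. On the ring $\mathbb Z_N$, consider

$$
\begin{cases}
dq_x=p_x\,dt,\\
dp_x=\big[\kappa(q_{x+1}-2q_x+q_{x-1})-V'(q_x)-\gamma p_x\big]dt+\sqrt{2\gamma T}\,dW_x .
\end{cases}\tag{1.1}
$$

Here $\kappa>0$ is the coupling, $T>0$ the temperature, $\gamma>0$ the friction, and the $W_x$ are independent Brownian motions. The Hamiltonian is $H=\sum_xh_x$, where

$$h_x=\tfrac12p_x^2+V(q_x)+\tfrac\kappa2e_x^2,\qquad e_x=q_{x+1}-q_x .$$

The Gibbs measure $\mu_N\propto e^{-H/T}$ is stationary and ergodic. Let $\lambda(\gamma,N)$ be the top Lyapunov exponent of the stochastic flow, given by the Furstenberg–Kesten theorem. The flow contracts volume at rate $N\gamma$, and for a pinned harmonic chain with small friction one would have $\lambda=-\gamma/2$.

For one quartic oscillator, Baxendale [2] proved that $\lambda$ is positive and of order $\gamma^{1/3}$, building on [3]. That analysis uses the periodic orbits of the Hamiltonian flow. In higher dimension, Bedrossian, Blumenthal and Punshon-Smith [4] introduced a method based on Fisher information, which proves chaos for weakly damped Lorenz 96 and Galerkin–Navier–Stokes systems [4, 5]. There the dimension is fixed first, and the admissible damping depends on it. For long anharmonic chains, chaos has been observed numerically, see for example [11].

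### 1.1 Main result

Let $\mu$ be the infinite-volume limit of $\mu_N$. The specific heat is

$$c(T)=\frac{d}{dT}\mathbb E_\mu h_0=\frac1{T^2}\sum_{x\in\mathbb Z}\operatorname{Cov}_\mu(h_0,h_x).$$

For harmonic chains $c(T)=1$. We show that any deviation from this value produces chaos.

**Theorem A.** *Suppose that $c(T)\ne1$. For every $K>0$ there exist $\gamma_0>0$ and $N_0$ such that*

$$\lambda(\gamma,N)\ge K\gamma\qquad\text{for all }0<\gamma\le\gamma_0\text{ and all }N\ge N_0 .$$

*In particular, $\liminf_{N\to\infty}\lambda(\gamma,N)>0$ for every sufficiently small $\gamma>0$.*

The hypothesis concerns only the equilibrium measure, and it is rarely violated.

**Theorem B.** *If $V(q)=aq^2+bq^{2m}$ with $a\ge0$ and $b>0$, then $c(T)<1$ for all $T>0$ and $\kappa>0$. For general $V$ and $\kappa$, the set $\{T:c(T)=1\}$ is discrete in $(0,\infty)$.*

Thus the weakly damped $\phi^4$ chain is chaotic in the thermodynamic limit at every temperature and coupling. This includes the nearly harmonic regimes of low temperature and of strong coupling.

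### 1.2 Structure of the paper

Section 2 introduces the variational equation and explains formally why the specific heat measures shear. Section 3 proves Theorem A by contradiction. A small exponent yields an integration by parts formula with constants independent of $N$ (Section 3.1). This controls the spatial profile of a tangent vector (Section 3.2) and allows us to pass to the infinite Hamiltonian chain (Section 3.3). Section 3.4 contains the central estimates on its Green function, and Section 3.5 shows that they imply $c(T)=1$. The appendices contain auxiliary estimates and the proof of Theorem B.

### 1.3 Further relations to other work and outlook

The link between Lyapunov exponents and entropy goes back to Furstenberg [10]. Our Lemma 3.1 is a finite-time form of the identity in [4], and the strategy of contradicting a bound on Fisher information by means of shear also comes from that paper. Further bounds in fixed dimension are given in [6, 16]. In infinite dimension, Lian, Liu, Lu and Zhang [14] obtain positive exponents for Navier–Stokes equations with specially constructed forces, by reduction to a planar Hopf normal form. No such reduction is available for (1.1).

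Our propagation estimates are of the classical type found in [8, 13]. The idea of deducing growth of derivatives from differences of action is familiar in symplectic dynamics [17]. The new ingredients are Sections 3.2 and 3.4, which replace the finite-dimensional compactness argument of [4].

The proof gives no explicit $\gamma_0$. It does not show that a positive fraction of the exponents is positive, and it gives no lower bound at $\gamma=0$. It uses both the pinning and the one-dimensional geometry, so it does not cover Fermi–Pasta–Ulam–Tsingou chains or higher-dimensional lattices.

## 2 Small friction limit and relation to the specific heat

### 2.1 Gibbs measures and the variational process

Write $u=(q,p)$. The transfer operator with kernel $\exp(-[V(q)+V(q')+\kappa(q-q')^2]/2T)$ is Hilbert–Schmidt and has a simple top eigenvalue. We use two standard consequences.

* **(G1)** The measures $\mu_N$ converge locally to $\mu$. Under $\mu$, and under $\mu_N$ for $N\ge n+2$, the density of $n$ consecutive sites is at most $C_n\prod_x e^{-(p_x^2/2+V(q_x))/T}$.
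* **(G2)** Under $\mu$, the sequence $(u_x)$ is a stationary Markov chain. Its maximal correlation and absolute regularity coefficients decay exponentially.

Throughout, $u(t)$ is stationary and $0\le\gamma\le1$. If $\delta q$ solves the linearization of (1.1), then $y=e^{\gamma t/2}\delta q$ solves

$$\ddot y=\mathcal A(t)y,\qquad(\mathcal Ay)_x=\kappa(y_{x+1}-2y_x+y_{x-1})-\big(V''(q_x)-\tfrac{\gamma^2}4\big)y_x .\tag{2.1}$$

Set $v=(y,\dot y)$ and write $v(t)=J(t,s)v(s)$, with $2\times2$ blocks $J_{zx}(t,s)$. This cocycle is symplectic, and its top exponent is

$$\Lambda=\lambda+\gamma/2 .$$

The Green function $G(z,t;x,s)$ is the value $y_z(t)$ of the solution with $y(s)=0$ and $\dot y(s)=\mathbf 1_x$. Conservation of the Wronskian gives

$$G(z,t;x,s)=-G(x,s;z,t).\tag{2.2}$$

Constants $C$ are independent of $N$ and $\gamma$. The symbol $\Gamma$ denotes a nonnegative function of the path $u$, possibly changing from line to line, such that every norm $\|\Gamma\|_p$, $p<\infty$, is bounded uniformly in $N$, $\gamma$ and the sites involved. On the ring, $|x|$ is the distance to $0$.

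**Lemma 2.1.** *Fix $t_0>0$. For $|s|,|t|\le t_0$ and $k=|z-x|$,*

$$\|J_{zx}(t,s)\|\le\Gamma\,\frac{|t-s|^k}{2^k\,k!}.$$

*Here $\Gamma$ can be chosen to depend only on $(t_0,x)$, or only on $(t_0,z)$.*

**Lemma 2.2.** *If $1\le r=|z-x|\le N/4$, then*

$$\mathbb P\Big(G(z,1;x,0)<\frac{\kappa^r}{2(2r+1)!}\Big)\le Ce^{-r}.$$

*Proofs.* See Appendix A. ∎

### 2.2 A formal derivation

Let $\gamma=0$, and let $L$ be the Lagrangian. Every solution of the variational equation satisfies

$$\frac d{dt}(p\cdot\delta q)=\delta L .$$

The equilibrium value of $L$ per site is $T-\mathbb E h_0$. A perturbation that raises the temperature by $\delta T$ therefore changes it by $(1-c(T))\delta T$. If $c(T)\ne1$, then $p\cdot\delta q$ grows linearly on average. This is shear, detected without any knowledge of individual orbits.

In an infinite chain, the growth at time $t$ is shared among roughly $t$ sites. The response to a local perturbation could thus stay bounded, with a nonzero average inside a light cone and zero average outside, as for the one-dimensional wave equation.

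We will show that $\Lambda=O(\gamma)$ excludes even this. It forces the response to be a uniform limit of Fourier transforms of finite measures, and such a function has the same large-scale average in every cone.

## 3 Proof of Theorem A

Suppose there are sequences $\gamma\to0$ and $N\to\infty$ along which $\Lambda/\gamma$ is bounded. We will prove that $c(T)=1$. The index of the sequence is suppressed, and constants may depend on the bound for $\Lambda/\gamma$.

### 3.1 Integration by parts for the variational process

Let $v(0)$ be a standard Gaussian vector, independent of $u$. Let $f_t$ be the density of $(u(t),v(t))$ with respect to $\mu_N\otimes dv$.

For fixed $N$, the process $\exp(H(u(t))/T-\gamma Nt)$ is a supermartingale, so $H^*=\sup_{s\le t}H(u(s))$ has exponential tails. Each derivative of the flow of $(u,v)$ up to time $t$ is bounded by $C_{N,t}(1+|v(0)|)\exp(C_{N,t}\sqrt{|H^*|})$. This justifies the differentiations and integrations by parts in this subsection.

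**Lemma 3.1.** *As $t\to\infty$ with $N$ and $\gamma$ fixed,*

$$\gamma T\int_0^t\sum_x\mathbb E\big|\partial_{p_x}\log f_s(u(s),v(s))\big|^2ds\le(2N+1)\Lambda t+o(t).$$

*Proof.* The transition semigroup $P_t$ of $(u,v)$ preserves $\mu_N\otimes dv$, because $\det J=1$. Given the path $u$, the vector $v(t)$ has density $f_0\circ J(0,t)$. The stationary dynamics is invariant under reversal of time together with the signs of $p$ and $\dot y$. Hence $f_t$ equals $P_tf_0$ composed with this change of signs. In particular it is smooth, positive and bounded.

Apply Itô's formula to $M\log M$ for the bounded martingale $M_s=P_{t-s}f_0(u(s),v(s))$, and integrate the initial condition against $\mu_N\otimes dv$. This shows that the left side of the assertion equals

$$\int f_0\log f_0-\int f_t\log f_t .$$

Comparison with the probability density proportional to $(1+|v|)^{-2N-1}$ bounds this by $(2N+1)\mathbb E\log(1+|v(t)|)+C_N$. The expectation is $\Lambda t+o(t)$. ∎

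By translation invariance all sites contribute equally, so the factor $N$ cancels. We now move the origin of time to an independent uniform point of $[t_*,2t_*]$, with $t_*=t_*(N,\gamma)$ large. Define

$$\sigma_x(s)=\partial_{p_x}\log f(u(s),v(s))-\frac{p_x(s)}T,\qquad Q(s)=\max_x\frac{|v_x(s)|}{\sqrt{|x|!}},$$

where $f$ is the density at the corresponding original time. We can choose $t_*\to\infty$ so that

$$\mathbb E\,\sigma_x(s)^2\le C\quad(|s|\le t_*),\qquad\mathbb E\log\frac{Q(1)}{Q(0)}\le1 .\tag{3.1}$$

The first bound follows from Lemma 3.1. For the second, $Q$ is a norm of $v$, so the expectation tends to $\Lambda$ as $t_*\to\infty$.

For a site $x$ and a compactly supported function $\eta$ of time, set

$$X^\eta_z(t)=\int\eta(s)V'''(q_x(s))\,y_x(s)\,G(z,t;x,s)\,ds,$$

$$S^\eta=\int\Big[\big(\ddot\eta+\gamma\dot\eta+(V''(q_x)+2\kappa)\eta\big)\sigma_x-\kappa\eta\,(\sigma_{x-1}+\sigma_{x+1})\Big]ds .$$

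Then $X^\eta$ solves (2.1). For a functional $F$ of solutions, $X^\eta F$ denotes its derivative at $y$ in the direction $X^\eta$, with the path $u$ held fixed.

**Lemma 3.2.** *Let $\eta\in C_c^\infty(-t_*,0)$. Let $F$ be a bounded measurable function of $u(0)$, $v(0)$ and the increments of $W$ after time $0$. Suppose that $F$ is $C^1$ in $v\neq0$, with $|v||\nabla_vF|$ bounded. Then*

$$\mathbb E[X^\eta F]=\mathbb E[FS^\eta].$$

*Proof.* Condition on the random origin and on the future increments. By approximation we may take $F\in C_c^\infty$ as a function of $(u,v)$. Let $\Psi_s$ be the flow of $(u,v)$ from time $s<0$ to time $0$. It is independent of $(u(s),v(s))$.

Write $S^\eta=\sum_z\int k_z(s)\sigma_z(s)\,ds$. The coefficients $k_z(s)$ depend only on $q(s)$, so integration by parts in $p_z$ gives

$$\mathbb E\big[k_z(s)\,\partial_{p_z}(F\circ\Psi_s)\big]=-\mathbb E\big[F\,k_z(s)\sigma_z(s)\big].$$

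Sum over $z$ and integrate over $s$. By Duhamel's formula, the left side becomes the expected first variation of $F$ under the additional force $k$ in (1.1). This force was chosen so that the variation of $q$ is $\eta(t)\mathbf 1_x$, which vanishes near $t=0$. The variation of $y$ solves

$$\delta\ddot y=\mathcal A\,\delta y-\eta V'''(q_x)y_x\mathbf 1_x$$

with zero data in the past. It therefore equals $-X^\eta$ near $t=0$. ∎

### 3.2 Tightness of the spatial profile

The vector $v$ may be concentrated far from the origin. To obtain a local limit, we must exclude arbitrarily steep tails. For $\omega\ge1$ put

$$\|v\|_{x,\omega}^2=\sum_z\frac{|v_z|^2}{\big(\omega^{|z-x|}\,|z-x|!\big)^2},\qquad\|v\|=\|v\|_{0,1}.$$

The next lemma says that the influence of a locally dominant site is unlikely to be cancelled.

**Lemma 3.3.** *Let $\nu=\|v(0)\|_{x,\omega}$ and $g=V'''(q_x(0))G(z,1;x,0)$. Uniformly in $x$, $z$, $\omega\ge1$ and $\delta\in(0,1)$,*

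$$\mathbb E\Big[g^2\,\frac{|v_x(0)|^2}{\nu^2}\,\mathbf 1\{|y_z(1)|\le\delta\nu\}\Big]\le C\omega\delta^{1/4}.$$

*Proof.* Put $\tau=\delta^{1/4}$. We may assume $3\tau\omega\le1$. For $-3\tau\le s\le0$, Lemma 2.1 gives $|v_x(s)|\le\Gamma\nu$ and $|v_{x\pm1}(s)|\le\Gamma\omega\nu$. Hence

$$y_x(s)=y_x(0)+s\dot y_x(0)+O(\Gamma\tau^2\omega\nu).\tag{3.2}$$

Fix an even probability density $\varphi\in C_c^\infty(-1,1)$. For $i=1,2$ let

$$\eta_i(s)=\tau^{-1}\varphi(s/\tau+i),\qquad b_i=y_x(0)-i\tau\dot y_x(0),\qquad D^2=b_1^2+b_2^2+\tau^2\nu^2 .$$

Then $\tau\nu\le D\le C\nu$. By (3.2) we have $|y_x|\le\Gamma D$ on $[-3\tau,0]$, and

$$X^{\eta_i}_z(1)=g\,b_i+O(\Gamma\tau\omega D).$$

The Cauchy data of $X^{\eta_i}$ at time $0$ have Euclidean norm at most $\Gamma D$. So the derivatives of $b_1,b_2,\nu$ and $D$ along $X^{\eta_i}$ are $O(\Gamma D)$.

Set $\xi=y_z(1)/(\delta\nu)$ and $F_i=g\,b_i\nu D^{-2}\arctan\xi$. Then $|F_i|\le\Gamma/\tau$, and

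$$\sum_{i=1}^2X^{\eta_i}F_i=\frac1{\delta(1+\xi^2)}\Big(g^2\,\frac{b_1^2+b_2^2}{D^2}+O(\Gamma\tau\omega)\Big)+O(\Gamma/\tau).$$

Lemma 3.2 applies to $F_i$ after a cutoff in $g$ and $J(1,0)$, which is removed by dominated convergence. By (3.1), $\mathbb E|F_iS^{\eta_i}|\le C\tau^{-3}$. Therefore

$$\mathbb E\Big[\frac{g^2}{1+\xi^2}\,\frac{b_1^2+b_2^2}{D^2}\Big]\le C(\tau\omega+\delta\tau^{-3})\le C\tau\omega .$$

Finally, $\tau^2|v_x(0)|^2\le C(b_1^2+b_2^2)$, which implies $|v_x(0)|^2/\nu^2\le C(b_1^2+b_2^2)/D^2$. ∎

**Proposition 3.4.** *Let $x_*$ attain the maximum in $Q(0)$, and let $k=|x_*|$.*

*i) We have $\mathbb E\log(1+k)\le C$.*

*ii) For each $\varepsilon>0$ there are $z$ and $\delta>0$ such that $\mathbb P(|y_z(1)|\le\delta\|v(0)\|)\le\varepsilon$ for all large $N$.*

*Proof.* We first find a constant $B\geq1$ such that, whenever $r=|z-x|$ satisfies $2+\log(1+|x|)\le r\le N/4$,

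$$\mathbb P\big(x_*=x,\ |y_z(1)|\le r^{-Br}|v_x(0)|\big)\le Ce^{-r}.\tag{3.3}$$

Take $\omega=1+|x|\le e^r$. Since $(|x|+j)!/|x|!\le\omega^jj!$, we have $\nu\le3|v_x(0)|$ on $\{x_*=x\}$. By Lemma 2.2 and (G1), there is $B_0$ such that $|g|\ge r^{-B_0r}$ outside an event of probability $Ce^{-r}$. Lemma 3.3 now gives (3.3) with $B=8B_0+12$.

i) Let $8\le n\le N/8$ be an integer, and put $r=n+\lceil2\log(2+k)\rceil$. Let $z$ be the site reached from $x_*$ by $r$ steps in the direction of the origin, so that $|z|=|k-r|$. Summing (3.3) over $x$ shows that, outside an event of probability $Ce^{-n}$,

$$\log\frac{Q(1)}{Q(0)}\ge\frac12\log\frac{k!}{|k-r|!}-Br\log r .$$

If $k\ge2r^{4B}$, the right side is at least $\frac r4\log\frac k2\ge\log(1+k)$. Otherwise $r\le Cn$, and the right side is at least $\log(1+k)-Cn^2$. Hence

$$Z=\log(1+k)-\log\frac{Q(1)}{Q(0)}\quad\text{satisfies}\quad\mathbb P(Z>Cn^2)\le Ce^{-n}.$$

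The remaining tail is controlled by the trivial bound $Z\le CN\log N+\log\|J(0,1)\|$, whose right side has $L^2$ norm at most $CN^2$. Thus $\mathbb EZ\le C+CN^2e^{-N/16}$, and (3.1) gives the claim.

ii) Choose $k_0$ with $\mathbb P(k>k_0)\le\varepsilon/2$. Take $z=2k_0+r_0$ with $r_0$ large, and sum (3.3) over $|x|\le k_0$. The claim follows because $|v_{x_*}(0)|\ge Q(0)\ge\|v(0)\|/3$. ∎

### 3.3 The limiting process

Let $\mathcal H$ be the Hilbert space of sequences on $\mathbb Z$ with norm $\|\cdot\|$. Call $F:\mathcal H\setminus\{0\}\to\mathbb R$ *admissible* if it is $C^1$, invariant under multiplication by positive numbers, and has bounded derivative on the unit sphere. We write $\mathbb E_q$ for conditional expectation given the path $q$.

**Proposition 3.5.** *There is a random triple $(q,y,\sigma)$ on $\mathbb Z\times\mathbb R$, with $y$ defined up to a positive factor, that has the following properties.*

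*i) Its law is invariant under the shifts $\theta_j$, $j\in\mathbb Z\times\mathbb R$, and $\mathbb E\int_0^1\sigma_0^2\,ds<\infty$.*

*ii) The path $u=(q,\dot q)$ solves (1.1) with $\gamma=0$. It is a measurable function of $u(0)$, which has law $\mu$. Lemma 2.1 holds along it.*

*iii) The field $y$ solves (2.1) with $\gamma=0$. For integer $t$ we have $v(t)\in\mathcal H$ and $v(s)=J(s,t)v(t)$. For each $(x,s)$, almost surely $y_x(s)\ne0$.*

*iv) Almost surely,*

$$\mathbb E_q[X^\eta F]=\mathbb E_q[FS^\eta]\tag{3.4}$$

*holds simultaneously for all sites, all compactly supported $\eta\in H^2(\mathbb R)$, all integers $t$ beyond the support of $\eta$, and all admissible functions $F$ of $v(t)$.*

*Proof.* Identify $\mathbb Z_N$ with an interval centred at $0$. The paths $u$ are tight for local uniform convergence, by (G1) and (1.1). So are the time primitives of $\sigma$, by (3.1). On $\{k\le k_0\}$ we have $|v_x(0)|\le\sqrt{k_0!\,|x|!}\,\|v(0)\|$. By Proposition 3.4 i), the vectors $v(0)/\|v(0)\|$ are therefore tight on the unit sphere of $\mathcal H$. Pass to a jointly convergent subsequence.

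Each term of the series for $J$ in Appendix A is a continuous local function of the path, and the tails of the series are uniformly small in every $L^p$. Hence $J$ converges jointly with the other variables, and so does $y/\|v(0)\|$.

A fixed space-time shift changes the law before the limit by $O(1/t_*)$ in total variation. The fields normalized at the old and at the new origin are positive multiples of each other, and both have nonzero limits. So the limits are positive multiples too. Together with Fatou's lemma this proves i). Property iii) follows, where nonvanishing uses Proposition 3.4 ii) and shift invariance.

For ii), couple two stationary solutions with marginal $\mu$ so that they agree at time $0$ and are conditionally independent. Their difference solves an equation of the form (2.1) with zero initial data, with a difference quotient of $V'$ in place of $V''$. Iterating the integral equation $n$ times and using (A.2) shows, as $n\to\infty$, that the difference vanishes. This also proves that the law of $u$ is unique.

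For iv), apply Lemma 3.2 to the product of an admissible function and a bounded continuous local function of $u(0)$. The variables $X^\eta F$ are bounded by $\Gamma$. The variables $S^\eta$ are bounded in $L^{3/2}$, and they are continuous functions of $u$ and the primitives of $\sigma$. So the identity passes to the limit. By ii) it gives (3.4) for fixed $F$, smooth $\eta$ and $t=0$, and by i) for every integer $t$.

Both sides of (3.4) are continuous in $\eta\in H^2$ with fixed support. Admissible functions can be approximated, boundedly and pointwise together with their derivatives, by a countable family of cylinder functions of $v/\|v\|$. Hence a single null set suffices. ∎

From now on we work with this limit.

### 3.4 Estimates for the Green function

The amplitude of $y$ may differ enormously between two distant points. To estimate $G$ between them, we perturb $y$ at the point of larger amplitude and observe it at the other. By (2.2), both choices measure the same number.

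A *cell* is a set $I=\{x\}\times[s,s+\tau]$, with $0<\tau\le1$, on which $V'''(q_x)$ does not vanish. We parametrize it affinely by $[0,1]$. Let $M_I\ge2$ be the smallest number that bounds

* $1/\tau$;
* $1/|V'''(q_x)|$, $|q_x|$, $|\dot q_x|$ and $|\ddot q_x|$ on $I$;
* $G$ and its first two derivatives in the source time, on $I\times I$.

Put $\|\sigma\|_I=\sum_{|z-x|\le1}\|\sigma_z\|_{L^2(s,s+\tau)}$.

Let $\mathfrak h=H^2_0(0,1)$ with norm $\|a''\|_{L^2}$. We will repeatedly use the inequality $\|ag\|_{\mathfrak h}\le C\|a\|_{\mathfrak h}\|g\|_{C^2}$. Define

$$\langle y,a\rangle_I=\int_0^1a(r)\,y_x(s+\tau r)\,dr,\qquad\rho_I=\max_{\|a\|_{\mathfrak h}=1}\langle y,a\rangle_I ,$$

and let $a_I$ be the maximizer. By Proposition 3.5 iii), almost surely $\rho_I>0$ for all cells.

For $a\in\mathfrak h$, let $X^a$ and $S^a$ correspond to $\eta(s+\tau r)=a(r)/\big(\tau V'''(q_x(s+\tau r))\big)$. Then

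$$X^a(j)=\langle y,a\,G(j;\cdot)\rangle_I,\qquad|S^a|\le M_I^C\,\|\sigma\|_I\,\|a\|_{\mathfrak h}.\tag{3.5}$$

The eigenfunctions of $d^4/dr^4$ with clamped ends give an orthonormal basis $(a_k)$ of $\mathfrak h$ with $\|a_k\|_{L^2}\le Ck^{-2}$. Fix $\varphi\in\mathfrak h$ with integral one, and set

$$Y_I=X^{a_I},\qquad A_I=S^{a_I}-\sum_kX^{a_k}\frac{\langle y,a_k\rangle_I}{\rho_I},\qquad\tilde A_I=\frac{Y_I\rho_I}{\rho_I},\qquad B_I=\frac{\langle y,\varphi\rangle_I}{\rho_I}.$$

By (3.5), $|\langle X^a,b\rangle_I|\le CM_I\rho_I\|a\|_{\mathfrak h}\|b\|_{L^2}$. Also $X^a\rho_I=\langle X^a,a_I\rangle_I$ and $a_I=\sum_k\rho_I^{-1}\langle y,a_k\rangle_I\,a_k$. The series in $A_I$ therefore converges boundedly, and

$$|A_I|+|\tilde A_I|\le M_I^C(1+\|\sigma\|_I),\qquad|B_I|\le C.\tag{3.6}$$

Given $\varepsilon\in(0,1)$, choose a smooth function $\chi:\mathbb R\to[0,1]$ that vanishes near $+\infty$ and satisfies

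$$\chi(\Theta)+\chi(-\Theta)=1,\qquad|\chi'|\le\varepsilon .$$

Then $\psi(\Theta)=e^\Theta\chi(\Theta)$ is a Schwartz function. For two cells put

$$\mathcal K(I,I')=\mathbb E_q\Big[B_{I'}\big(A_I\psi(\Theta)+\tilde A_I\psi'(\Theta)\big)\Big],\qquad\Theta=\log\frac{\rho_{I'}}{\rho_I}.$$

**Lemma 3.6.** *Let $I,I'$ be cells with left endpoints $i,j$. Let $\Omega$ bound the function $G-G(j;i)$ on $I'\times I\cong[0,1]^2$, together with its first two derivatives in each variable separately. Then, with an absolute constant $C$,*

$$\big|G(j;i)-\mathcal K(I,I')+\mathcal K(I',I)\big|\le C\big(\varepsilon|G(j;i)|+\Omega\big).$$

*Proof.* Let

$$F=B_{I'}\psi(\Theta)=\frac{\langle y,\varphi\rangle_{I'}}{\rho_I}\,\chi(\Theta).$$

Apply (3.4) to the field $X^{a_k}$ of the cell $I$ and the function $F\langle y,a_k\rangle_I/\rho_I$. Summing over $k$ gives

$$\mathbb E_q[Y_IF]=\mathbb E_q[FA_I].\tag{3.7}$$

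To justify this, take an integer $t$ beyond both cells, and insert smooth cutoff factors in $\rho_I/(\delta\|v(t)\|)$ and $\rho_{I'}/(\delta\|v(t)\|)$ that vanish near zero. The resulting functions are admissible. For fixed $q$, the derivatives of $\log\rho_I$ and $\log\|v(t)\|$ along $X^a$ are $O(\|a\|_{\mathfrak h})$, and that of $\log\rho_{I'}$ is $O(e^{-\Theta}\|a\|_{\mathfrak h})$. Since $F=O(1\wedge e^\Theta)$, dominated convergence removes the cutoffs as $\delta\to0$. The same bounds, with (3.5), justify the summation over $k$.

Direct differentiation gives

$$Y_IF=\chi(\Theta)\frac{\langle Y_I,\varphi\rangle_{I'}}{\rho_I}+B_{I'}\chi'(\Theta)\frac{\langle Y_I,a_{I'}\rangle_{I'}}{\rho_I}-B_{I'}\tilde A_I\psi'(\Theta).$$

By (3.5) and $\langle y,a_I\rangle_I=\rho_I$, we have $Y_I=\rho_I\big(G(j;i)+O(\Omega)\big)$ on $I'$. Thus (3.7) reads

$$\mathcal K(I,I')=\mathbb E_q[\chi(\Theta)]\,G(j;i)+O\big(\varepsilon|G(j;i)|+\Omega\big).$$

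Exchanging the cells and using (2.2) gives

$$\mathcal K(I',I)=-\mathbb E_q[\chi(-\Theta)]\,G(j;i)+O\big(\varepsilon|G(j;i)|+\Omega\big).$$

Subtract the two identities. ∎

We need a supply of cells. Let $\alpha_x=4\kappa+2+\sup_{[0,1]}|V''(q_x)|$.

**Lemma 3.7.** *For every $\varepsilon\in(0,1)$ there is $\Gamma$ such that each subinterval of $\{x\}\times[0,1]$ of length $\varepsilon/\alpha_x$ contains a cell with $M_I\le\Gamma$.*

*Proof.* See Appendix B. ∎

**Proposition 3.8.** *Let $\mathcal G(x,z)$ be the supremum of $|G(z,t;x,s)|$ over $s\in[0,1]$ and $t\in[t_1,t_1+1]$. Then $\|\mathcal G(x,z)\|_{3/2}\le C$, uniformly in $x$, $z$ and $t_1\in\mathbb R$.*

*Proof.* Fix $t_1$. Let $\mathcal G^+(x,z)$ be the maximum of $\mathcal G(x',z')$ over $|x'-x|\le1$ and $|z'-z|\le1$. By (2.1), (2.2) and the mean value theorem,

$$|\partial_sG|,\ |\partial_s^2G|\le\alpha_x\,\mathcal G^+(x,z)$$

on the product of the two unit intervals. The same holds for derivatives in $t$, with the analogous quantity $\alpha_z'$ for $[t_1,t_1+1]$.

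Given $(s,t)$, choose subintervals of lengths $\varepsilon/\alpha_x$ and $\varepsilon/\alpha'_z$ containing $s$ and $t$, and take cells in them from Lemma 3.7. Both $\Omega$ and $|G(z,t;x,s)-G(j;i)|$ are then $O(\varepsilon\mathcal G^+)$. Lemma 3.6 yields

$$\mathcal G(x,z)\le Z_\varepsilon(x,z)+C_1\varepsilon\,\mathcal G^+(x,z),$$

where $C_1$ is absolute and $Z_\varepsilon$ bounds the two terms $\mathcal K$. By (3.6), Hölder's inequality and shift invariance, $\|Z_\varepsilon\|_{3/2}\le C_\varepsilon$, independently of $x$, $z$ and $t_1$.

The number $\mathfrak g=\sup_{x,z}\|\mathcal G(x,z)\|_{3/2}$ is finite by Lemma 2.1, and it satisfies $\mathfrak g\le C_\varepsilon+9C_1\varepsilon\mathfrak g$. Choose $\varepsilon$ with $9C_1\varepsilon\le1/2$. ∎

For a local function $f$ of the configuration, write $f_x(t)$ for its translate by $x$, evaluated at $u(t)$.

**Proposition 3.9.** *Let $f,g$ be local functions with all moments finite, and let*

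$$R(x,t)=\mathbb E\big[f_0(0)\,G(x,t;0,0)\,g_x(t)\big].$$

*Then $R$ is bounded. For every $\zeta\in C_c^\infty(\mathbb R^2)$ with integral zero,*

$$\lim_{\ell\to\infty}\ell^{-2}\sum_x\int\zeta(x/\ell,t/\ell)\,R(x,t)\,dt=0.\tag{3.8}$$

*Proof.* Boundedness follows from Proposition 3.8. Fix $\varepsilon\in(0,1)$. Let $E$ be the event that $I=\{0\}\times[0,\tau]$ is a cell, that $\tau\alpha_0\le\varepsilon$, and that $M_I$, $|f_0(0)|$ and $|g_0(0)|$ are at most $M$. Choosing first $\tau$ small and then $M$ large, we have $\mathbb P(E)\ge1-\varepsilon^6$.

On $E\cap\theta_j^{-1}E$, apply Lemma 3.6 to $I$ and $I+j$. Proposition 3.8 and Hölder's inequality control both the error term and the complement of this event. We obtain $\sup_j|R(j)-R_\varepsilon(j)|\le C\varepsilon$, where $R_\varepsilon(j)$ is a sum of four terms of the form

$$\mathbb E\big[\Phi\cdot(\Phi'\circ\theta_j)\cdot\psi_*(\Theta_j)\big],\qquad\Theta_j=\log\frac{\rho_{I+j}}{\rho_I}.$$

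Here $\Phi,\Phi'\in L^2$ by (3.6), and $\psi_*$ is a Schwartz function. Note that $\rho_{I+j}$ is defined and positive whether or not $I+j$ is a cell.

Since $\Theta_{j+j'}=\Theta_j+\Theta_{j'}\circ\theta_j$, the formula

$$U_\xi(j)\Phi'=e^{\mathrm i\xi\Theta_j}\,\Phi'\circ\theta_j$$

defines, for each real $\xi$, a unitary representation of $\mathbb Z\times\mathbb R$. It is measurable, hence strongly continuous. By the spectral theorem, $j\mapsto\mathbb E[\Phi\,U_\xi(j)\Phi']$ is the Fourier transform of a measure of total variation at most $\|\Phi\|_2\|\Phi'\|_2$. Fourier inversion for $\psi_*$ shows that $R_\varepsilon$ is the Fourier transform of a finite measure.

Every character of $\mathbb Z\times\mathbb R$ satisfies (3.8), including the trivial one because $\int\zeta=0$. By dominated convergence, so does $R_\varepsilon$. Now let $\varepsilon\to0$. ∎

### 3.5 Shear from the specific heat

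For local functions define

$$\langle\!\langle f,g\rangle\!\rangle=\sum_x\operatorname{Cov}_\mu(f_0,g_x),\qquad|||f|||^2=\langle\!\langle f,f\rangle\!\rangle .$$

A *local field* $w=(w^q_z,w^p_z)_z$ is a vector field with finitely many nonzero components, each a smooth compactly supported function of finitely many coordinates. Put

$$\mathcal Dw=T^{-1}w\cdot\nabla H-\operatorname{div}w .$$

The next lemma says that a change of temperature can be approximated by local fields.

**Lemma 3.10.** *We have $\inf_w|||\mathcal Dw-h|||=0$.*

*Proof.* See Appendix B. ∎

*Proof of Theorem A.* Let $L_x=p_x^2-h_x$ be the Lagrangian density. Positions and momenta are independent under $\mu$, so

$$\langle\!\langle h,L\rangle\!\rangle=(1-c(T))\,T^2 .\tag{3.9}$$

Fix a local field $w$, and let $(\delta q,\delta p)(t)=J(t,0)w(u(0))$. The corresponding variation of $L_x$ satisfies

$$\mathbb E[\delta L_x(t)]=\mathbb E\big[\mathcal Dw(u(0))\,L_x(t)\big].$$

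On a finite ring with $\gamma=0$ this is integration by parts. It passes to the limit by Lemma 2.1 and the uniqueness of the law of $u$ shown in Proposition 3.5. The equations of motion give

$$\delta L_x=\partial_t(p_x\,\delta q_x)-\kappa\,(e_x\,\delta q_{x+1}-e_{x-1}\,\delta q_x).$$

With $R_1=\mathbb E[p_x\delta q_x]$ and $R_2=\kappa\,\mathbb E[e_{x-1}\delta q_x]$, we obtain

$$\mathbb E\big[\mathcal Dw(u(0))\,L_x(t)\big]=\partial_tR_1(x,t)-R_2(x+1,t)+R_2(x,t).\tag{3.10}$$

Now $\delta q_x(t)=\sum_z\big(G(x,t;z,0)w^p_z-\partial_sG(x,t;z,0)w^q_z\big)$. Stationarity gives

$$-\mathbb E[f\,\partial_sG\,g]=\mathbb E[\dot f\,G\,g]+\partial_t\mathbb E[f\,G\,g],$$

where $f$ is evaluated at time $0$ and $g$ at time $t$. So $R_1$ and $R_2$ are finite sums of translates of functions covered by Proposition 3.9, and of their time derivatives.

Test (3.10) against any $\zeta\in C_c^\infty(\mathbb R^2)$ at scale $\ell$, and move all derivatives and differences onto $\zeta$. The first derivatives of $\zeta$ have integral zero, and higher derivatives contribute $O(1/\ell)$. Therefore

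$$\lim_{\ell\to\infty}\ell^{-1}\sum_x\int\zeta(x/\ell,t/\ell)\,\mathbb E\big[\mathcal Dw(u(0))\,L_x(t)\big]\,dt=0.\tag{3.11}$$

We evaluate this limit in a second way. Fix $\varphi\in C_c^\infty(\mathbb R)$ with $\int\varphi^2=1$, and set

$$\Xi_\ell(f,t)=\ell^{-1/2}\sum_x\varphi(x/\ell)\big(f_x(t)-\mathbb Ef\big).$$

By (G2), $\mathbb E[\Xi_\ell(f,t)\Xi_\ell(g,t)]\to\langle\!\langle f,g\rangle\!\rangle$.

Given $\varepsilon>0$, choose $w$ with $|||\mathcal Dw-h|||\le\varepsilon$. In (3.11) take $\zeta(x,t)=\zeta_1(x)\zeta_2(t)$, where $\zeta_1(x)=\int\varphi(z)\varphi(x+z)\,dz$ and $\zeta_2$ is a smooth probability density supported in $[0,\varepsilon]$. The Riemann sums for $\zeta_1$ have error $O(\ell^{-2})$, and $\mathbb E\,\mathcal Dw=0$. Hence

$$\lim_{\ell\to\infty}\ell^{-1}\int\zeta_2(t/\ell)\,\mathbb E\big[\Xi_\ell(\mathcal Dw,0)\,\Xi_\ell(L,t)\big]\,dt=0.\tag{3.12}$$

Energy is locally conserved: $\dot h_x=\kappa(e_xp_{x+1}-e_{x-1}p_x)$. The variables $e_{x-1}p_x$ are orthogonal in $L^2(\mu)$, so summation by parts gives $\|\partial_t\Xi_\ell(h,t)\|_2\le C/\ell$. Thus, uniformly for $0\le t\le\varepsilon\ell$,

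$$\|\Xi_\ell(\mathcal Dw,0)-\Xi_\ell(h,t)\|_2\le C\varepsilon+o(1).$$

Inserting this in (3.12) yields $|\langle\!\langle h,L\rangle\!\rangle|\le C\varepsilon$. Since $\varepsilon$ was arbitrary, (3.9) gives $c(T)=1$.

So if $c(T)\ne1$, then $\Lambda/\gamma\to\infty$ along every sequence with $\gamma\to0$ and $N\to\infty$. As $\lambda=\Lambda-\gamma/2$, this is the assertion. ∎

## A Propagation estimates

*Proof of Lemma 2.1.* Let $F(q)=e^{\vartheta q^{2m}}$ with $\vartheta>0$ small. We have

$$\sup_{|t|\le t_0}F(q_x(t))\le F(q_x(0))+\int_{-t_0}^{t_0}|F'(q_x)p_x|\,dt,$$

and the right side has bounded expectation by (G1). Consequently $\beta_x=2\kappa+1+\sup_{|t|\le t_0}|V''(q_x)|$ satisfies

$$\|\beta_x\|_p\le Cp^{1-1/m}\qquad(p\ge1).\tag{A.1}$$

For $s<t$, Picard iteration gives $G=(t-s)\,\mathrm{Id}+\sum_{n\ge1}G_n$, where

$$G_n=\int_{s<s_1<\dots<s_n<t}(t-s_n)\,\mathcal A(s_n)\,(s_n-s_{n-1})\cdots\mathcal A(s_1)\,(s_1-s)\,ds_1\cdots ds_n .$$

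The case $t<s$ follows from (2.2). The scalar factors integrate to $(t-s)^{2n+1}/(2n+1)!$. The matrix product is a sum over paths with $n$ steps in $\{-1,0,1\}$.

Let $\Pi_n$ be the sum, over the $3^n$ paths starting at $x$, of the product of the corresponding $n$ factors $\beta$. By (A.1) and Hölder's inequality,

$$\|\Pi_n\|_p\le\big(C(np)^{1-1/m}\big)^n.\tag{A.2}$$

The entries of $J$ are obtained from $G$ by at most one derivative in each of $s$ and $t$, and only terms with $n\ge k$ contribute. The lemma therefore holds with

$$\Gamma=C+\sum_{n\ge1}C^n\,\frac{n!}{(2n)!}\,\Pi_n .$$

This series converges in every $L^p$ by (A.2). Counting paths by their endpoint $z$ gives the other version. ∎

*Proof of Lemma 2.2.* The first nonzero term is $G_r=\kappa^r/(2r+1)!$. A path of length $r+j$ from $x$ to $z$ contains $r$ steps in one common direction, each of weight $\kappa$. So there are at most $2\binom{r+j}{j}3^j$ such paths. Moreover,

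$$\binom{r+j}{j}\frac{(2r+1)!}{(2r+2j+1)!}\le\frac1{(4r)^j\,j!}.$$

Applying (A.1) to the remaining $j$ factors, we find for $j\geq1$ that

$$\|G_{r+j}/G_r\|_r\le\frac{2\big(C(jr)^{1-1/m}\big)^j}{r^j\,j!}\le(Cr^{-1/m})^j .$$

For large $r$ it follows that $\|G/G_r-1\|_r\le1/(2e)$. Markov's inequality finishes the proof. ∎

## B Equilibrium estimates

*Proof of Lemma 3.7.* Take $x=0$, and order the coordinates as $\dots,q_{-1},p_{-1},q_0,p_0,q_1,\dots$. By induction from the equations of motion, $q_0^{(2j)}$ equals $\kappa^jq_j$ plus a polynomial in earlier coordinates. Likewise $q_0^{(2j+1)}$ equals $\kappa^jp_j$ plus a polynomial in earlier coordinates. This change of variables is triangular with constant Jacobian. By (G1), the vector $(q_0^{(j)}(s))_{0\le j<4n}$ therefore has a bounded density, for every $n$.

Let $q_*$ be a real zero of $V'''$, and put $l=\delta^{1/(8n)}$. If $|q_0-q_*|\le\delta$ on $[s,s+l]$, Taylor's formula and the equivalence of norms on polynomials give, for $j<4n$,

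$$|(q_0-q_*)^{(j)}(s)|\le C_n\Big(l^{-j}\delta+l^{8n-j}\sup|q_0^{(8n)}|\Big)\le\Gamma\delta^{1/2}.$$

Outside an event of probability $O(\delta^n)$, the right side is at most $\delta^{1/4}$. By the density bound, the probability that $|q_0-q_*|\le\delta$ on $[s,s+l]$ is $O(\delta^n)$.

Let $d(s)$ be the minimum of $1$ and the distance from $q_0(s)$ to the real zeros of $V'''$. Let $d_*$ be the infimum of $\sup d$ over subintervals of $[0,1]$ of length $\varepsilon/\alpha_0$. We have $\mathbb P(\varepsilon/\alpha_0<2l)=O(\delta^n)$. A union bound over a grid of mesh $l$ then gives $\mathbb P(d_*<\delta)=O(\delta^{n-1})$. So $1/d_*$ has all moments.

Each of these subintervals contains an interval of length

$$\min\Big(\frac{\varepsilon}{2\alpha_0},\ \frac{d_*}{2\sup_{[0,1]}|p_0|}\Big)$$

on which $d\ge d_*/2$, and hence $|V'''(q_0)|\ge d_*^{2m}/C$. This is the required cell. The other quantities in $M_I$ have all moments by (G1) and Lemma 2.1. ∎

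*Proof of Lemma 3.10.* Let

$$H_n=\sum_{x=0}^n(h_x-\mathbb Eh),\qquad g=\mathbb E[H_n\mid u_0,q_{n+1}].$$

Consider local fields that depend on $u_0,\dots,u_n,q_{n+1}$ and have components only at the sites $1,\dots,n$. An $L^2$ function of these variables that is orthogonal to every such $\mathcal Dw$ has zero weak gradient in $u_1,\dots,u_n$. It is thus a function of $(u_0,q_{n+1})$, and so it is orthogonal to $H_n-g$. Hence $H_n-g$ is an $L^2$ limit of functions $\mathcal Dw$.

By (G2), functions of $n+2$ consecutive sites satisfy $|||f|||^2\le Cn\|f\|_2^2$. Since $|||H_n-(n+1)h|||=0$, we conclude that

$$\inf_w|||\mathcal Dw-h|||^2\le\frac{|||g|||^2}{(n+1)^2}\le\frac{C\operatorname{Var}g}{n}.$$

We now use the covariance inequality $|\operatorname{Cov}(f,f')|\le C\alpha^{1/2}\|f\|_4\|f'\|_4$, where $\alpha$ is the strong mixing coefficient between $f$ and $f'$. By (G2), this coefficient for $g$ and $h_x$ decays exponentially in $\min(x,n-x)$. Therefore

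$$\operatorname{Var}g=\operatorname{Cov}(g,H_n)\le C\|g\|_4\le C\|H_n\|_4=o(n),$$

by the ergodic theorem in $L^4$. ∎

*Proof of Theorem B.* Let $V=aq^2+bq^{2m}$. On the ring, let $U$ be the total potential energy and $U_*=b\sum_xq_x^{2m}$. Then $q\cdot\nabla U=2U+(2m-2)U_*$. Integration by parts gives $\mathbb E[q\cdot\nabla U]=NT$ and $\operatorname{Cov}(q\cdot\nabla U,F)=T\,\mathbb E[q\cdot\nabla F]$. Taking $F=U$ and $F=U_*$ yields

$$2\operatorname{Var}U+(2m-2)\operatorname{Cov}(U,U_*)=NT^2,$$

$$2\operatorname{Cov}(U,U_*)+(2m-2)\operatorname{Var}U_*=2mT\,\mathbb EU_* .$$

For strictly convex $U$, the Brascamp–Lieb inequality [7] states that $\operatorname{Var}F\le T\,\mathbb E[\nabla F\cdot(\nabla^2U)^{-1}\nabla F]$. Since $\nabla^2U\ge\nabla^2U_*$, it gives $\operatorname{Var}U_*\le\frac{2m}{2m-1}T\,\mathbb EU_*$. The second identity then implies $\operatorname{Cov}(U,U_*)\ge\frac m{2m-1}T\,\mathbb EU_*$. Using the first identity and letting $N\to\infty$, we obtain

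$$c(T)=\frac12+\lim_{N\to\infty}\frac{\operatorname{Var}U}{NT^2}\le1-\frac{m(m-1)}{2m-1}\cdot\frac{b\,\mathbb E_\mu q_0^{2m}}T<1 .$$

For general $V$, the top eigenvalue of the transfer operator is simple and isolated, so $c$ is real-analytic on $(0,\infty)$. The identity $\mathbb E[q_0V'(q_0)]+\kappa\,\mathbb Ee_0^2=T$ shows that $\mathbb Eq_0^{2m}=O(T)$ as $T\to\infty$. Lower moments are therefore $o(T)$, and

$$\frac{\mathbb Eh_0}T\longrightarrow\frac12+\frac1{2m}<1 .$$

Hence $c$ is not identically $1$, and the zeros of $c-1$ are isolated. ∎
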